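# The Coulomb Phase of Multinomial Dimers in Three and More Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dimers on a bipartite lattice of dimension $d\ge3$ are predicted to be in a Coulomb phase: their flow should scale to a divergence-free Gaussian field, and their correlations should decay like a dipole interaction. We prove both statements for the multinomial dimer model at every fixed, sufficiently large multiplicity $N$. The periodic graph is arbitrary, and the weights need not have any symmetry. The proof extends the renormalisation group analysis of Adams, Kotecký and Müller [AKM] from gradient fields to integer flows. It also covers Eulerian orientations of multigraphs.

## 1. Introduction

Our aim is twofold. We establish the Coulomb phase for a family of dimer models in dimensions $d\ge3$. To do so, we carry the symmetry-free fine tuning of [AKM] over to integer-valued fields with a local conservation law.

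A perfect matching of a bipartite graph is a flow with unit sources at white vertices and unit sinks at black ones. Its fluctuation is therefore divergence-free. In the plane this leads to a height function and to the Gaussian free field [Ke, KOS, GMT], by arguments that start from Kasteleyn's determinants. For the cubic lattice, Huse, Krauth, Moessner and Sondhi [HKMS] predicted a Gaussian divergence-free field and dipolar correlations.

The results available for $d\ge3$ are of a different kind. Taggi [Ta] proved long-range order of monomer correlations by reflection positivity. Chandgotia, Sheffield and Wolfram [CSW] obtained a large deviation principle. Kenyon and Pohoata [KP] introduced the *multinomial* model, the ordinary dimer model on the graph in which every vertex is replaced by $N$ copies. They proved Gaussian fluctuations as $N\to\infty$ on a fixed graph. Kenyon and Wolfram [KW] determined limit shapes when first $N$ and then the volume diverge. We know of no published proof of the Gaussian limit or of the dipolar law at finite $N$.

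Here we prove both with $N$ large but fixed, while the volume diverges. For Gaussian edge weights, integer flows are dual to the Villain model, whose massless phase was analysed in [FS, DW]. For dimers the dual weights are complex, the edge variables meet a hard wall, and a tilt destroys the lattice symmetries.

Our scheme is that of [AKM], which builds on [BY, Bry]. The Gaussian reference measure depends on a free matrix, and this matrix is tuned by a fixed point argument for the whole trajectory. We also borrow the following devices:

- polynomial finite range decompositions from [Ba];
- weights defined by exact Gaussian integration, and the reblocking of small polymers into single blocks, from [ABKM];
- a preliminary Gaussian smoothing of the integer constraint, in the spirit of [FS, BPR].

The additional ingredient is a notion of locality expressed through vector potentials. It lets us treat a vortex loop as a polymer, although its weight depends on the flux through a spanning surface.

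Section 2 states the results and Section 3 outlines the proof. Section 4 formulates the main steps and deduces the Gaussian limit. These steps are proved in Sections 5–8. Section 9 treats correlations, and two appendices contain auxiliary facts.

The method is perturbative. It does not reach $N=1$ on the cubic lattice, and we treat only periodic boundary conditions with dyadic side length.

## 2. Setting and Results

### 2.1. Setup

Let $d\ge3$. Let $G$ be a connected, locally finite graph with vertices in $\mathbb R^d$, invariant under $\mathbb Z^d$ and with finitely many orbits of vertices. Orient the edges periodically and label them $e=(x,i)\in\mathbb Z^d\times\{1,\dots,m\}$. Let $\tau_i\in\mathbb R^d$ be the vector from the tail to the head of $(x,i)$, and let $d_0$ be the gradient on $G$.

For $\ell$ a power of $2$, put $\mathbb T=(\mathbb Z/\ell\mathbb Z)^d$ and $G_\ell=G/\ell\mathbb Z^d$. Functions on edges are *fields* $\mathbb T\to\mathbb R^m$. Vectors in $\mathbb R^m$ are identified with constant fields.

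Suppose that $G$ has a periodic bipartition, with edges oriented from white to black. Let $c\in(0,\infty)^m$ satisfy $\sum_{e\ni v}c_e=1$ at every vertex. On the cubic lattice $(\frac12\mathbb Z)^d$, for instance, any positive weights depending only on the direction of $\tau_i$ can be normalised in this way.

Replace each vertex of $G_\ell$ by $N$ copies and each edge $e$ by a complete bipartite graph with edge weights $c_e$. Sample a perfect matching with probability proportional to its weight, and let $M_e$ count the dimers over $e$. Counting lifts gives the *multinomial dimer measure*
$$
P_\ell(M)\propto\prod_e\frac{(Nc_e)^{M_e}}{M_e!}\,\prod_v\mathbf 1\Big\{\sum_{e\ni v}M_e=N\Big\}.\tag{2.1}
$$

For a second example, let $G$ be arbitrary and replace each edge of $G_\ell$ by $2N$ parallel edges. In a uniform *Eulerian orientation*, let $N+M_e$ be the number of copies of $e$ that point forward.

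### 2.2. Main result

For smooth $f:\mathbb R^d/\mathbb Z^d\to\mathbb R^d$ set
$$
\Phi_\ell(f)=\ell^{-d/2}\sum_{x,i}(M_{x,i}-E_\ell M_{x,i})\;\tau_i\cdot f(x/\ell).
$$
We say that laws $P_\ell$ are in a *Coulomb phase* if there are a positive definite $d\times d$ matrix $\Sigma$ and vectors $\beta_i\in\mathbb R^d$, with $\sum_i\tau_i\otimes\beta_i=\Sigma$, such that the following hold.

**(I)** For every smooth $f$,
$$
\lim_{\ell\to\infty}\log E_\ell\, e^{\Phi_\ell(f)}=\frac12\sum_{k\in\mathbb Z^d}\overline{\hat f(k)}\cdot\Big(\Sigma-\frac{\Sigma k\otimes\Sigma k}{k\cdot\Sigma k}\Big)\hat f(k),
$$
where the fraction is omitted for $k=0$.

**(II)** Let $g_\Sigma$ be the Green function of $-\nabla\cdot\Sigma\nabla$ on $\mathbb R^d$. Then, as $|x|\to\infty$,
$$
\limsup_{\ell\to\infty}\big|\operatorname{Cov}_\ell(M_{0,i},M_{x,j})-(\beta_i\cdot\nabla)(\beta_j\cdot\nabla)g_\Sigma(x)\big|=O(|x|^{-d-1/4}).
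$$

By linearity, (I) gives joint convergence, in law and in moments, to a divergence-free Gaussian field. The main term in (II) is homogeneous of degree $-d$. It does not vanish identically, because the $\beta_i$ span $\mathbb R^d$.

**Theorem 2.1 (Coulomb phase).** *There is $N_0=N_0(G,c)$ such that the multinomial dimer measures (2.1) are in a Coulomb phase for every $N\ge N_0$. The same holds for Eulerian orientations, with $N_0=N_0(G)$.*

This follows from a general theorem on flows and a verification of its hypothesis.

**Theorem 2.2.** *Given $G$, $c\in(0,\infty)^m$, $\theta\in(0,1)$ and $\kappa>0$, there are $\varepsilon_0,N_0>0$ with the following property. Let $N\ge N_0$, and let $\mu\in\mathbb R^m$ be such that $d_0^*\mu$ is integer-valued. Let $W_i:\mathbb Z\to[0,\infty)$ have the form*
$$
W_i(M)=e^{-z^2/2}(1+\mathcal K_i(z)),\qquad z=(M-\mu_i)/\sqrt{Nc_i},
$$
*where $\mathcal K_i$ is entire, real on $\mathbb R$, and*
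$$
|\mathcal K_i(x+\mathrm iy)|\le\varepsilon_0\,e^{\theta x^2/2+\kappa y^2}.\tag{2.2}
$$
*Then the laws $P_\ell(M)\propto\prod_{x,i}W_i(M_{x,i})$ on integer fields with $d_0^*M=d_0^*\mu$ are well defined for large $\ell$ and are in a Coulomb phase.*

**Proposition 2.3.** *Both examples have this form, with $\theta,\kappa$ independent of $N$. For any $\varepsilon_0>0$, the bound (2.2) holds once $N$ is large.*

### 2.3. Proof for the two examples

We drop the index $i$. For dimers, take $\mu=Nc$ and let $p(M)$ be the Poisson$(\mu)$ weights, set to zero outside $[0,2N]$. This truncation does not affect (2.1). For orientations, take $\mu=0$, $c=\frac12$ and $p(M)=4^{-N}\binom{2N}{N+M}$.

**Step 1.** The function $\chi(t)=\sum_Mp(M)e^{\mathrm it(M-\mu)}$ satisfies
$$
|\chi(x+\mathrm iy)|\le C\exp\big(-N\operatorname{dist}(x,2\pi\mathbb Z)^2/C+CNy^2\big).\tag{2.3}
$$
For $|y|\ge\frac1{10}$ this follows from $|\chi|\le e^{2N|y|}$. For $|y|\le\frac1{10}$, the untruncated Poisson sum has modulus $\exp(\mu(e^{-y}\cos x-1+y))$, and the omitted tail is $O(e^{-N/C})$ by Chernoff's bound. For orientations, $|\chi|=(\frac12(\cosh y+\cos x))^N$. In both cases (2.3) follows.

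**Step 2.** Put $\varrho(t)=\sqrt{N/2\pi}\int_{-\pi}^\pi e^{-N(t-a)^2/2}\,da$. Its translates by $2\pi\mathbb Z$ sum to $1$, and
$$
|\varrho(x+\mathrm iy)|\le\exp\big(\tfrac N2y^2-\tfrac N2(|x|-\pi)_+^2\big).
$$
Hence $f_N(t)=(\chi\varrho)(t/\sqrt{Nc})$ obeys $|f_N(x+\mathrm iy)|\le Ce^{-x^2/C+Cy^2}$. Also $f_N(t)\to e^{-t^2/2}$ for real $t$. Define
$$
F_N(z)=(2\pi)^{-1/2}\int_{\mathbb R}f_N(t)e^{-\mathrm itz}\,dt.
$$
For integer $M$, the function $\chi(t)e^{-\mathrm it(M-\mu)}$ is $2\pi$-periodic. Therefore $F_N((M-\mu)/\sqrt{Nc})=\sqrt{2\pi Nc}\,p(M)$.

Shifting the contour gives $|F_N(x+\mathrm iy)|\le Ce^{-x^2/C+Cy^2}$. Dominated convergence gives $F_N\to e^{-z^2/2}$ locally uniformly. Thus $\mathcal K=e^{z^2/2}F_N-1$ tends to zero locally uniformly and is bounded by $Ce^{\theta'x^2/2+\kappa'y^2}$ with $\theta'<1$. Any $\theta\in(\theta',1)$ and $\kappa>\kappa'$ will do. ∎

## 3. The Strategy of the Proof

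Poisson summation replaces integer flows by real divergence-free flows coupled to vortices. Integrating out a short-range part of the flow makes the vortices exponentially rare. This leaves a dilute polymer gas in a Gaussian field whose correlations are not summable.

We integrate that field scale by scale. At each scale the activity is split as $K_k=H_k+I_k$. The *ideal Hamiltonian* $H_k$ contains the finitely many expanding or marginal directions, and the *irrelevant part* $I_k$ contracts.

The initial value $H_0$ is free, because it can be compensated by changing the normalisation, the mean and the stiffness matrix $Q$ of the Gaussian field. We choose it so that $K_k\to0$. The tuned Gaussian field then determines $\Sigma$ and the $\beta_i$. Only continuity in $Q$ is needed, so the loss of regularity treated in [AKM] does not arise.

Constants $C$ depend only on $G,c,\theta,\kappa$. Constants $C_L$ may also depend on the scale factor $L$. We choose $L$ large, then a polymer weight $A=A(L)$, then a small radius $\rho$, and finally $\varepsilon_0$ and $N_0$.

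## 4. Detailed Setting of the Main Steps

### 4.1. Potentials and finite range decomposition

We write $O(p)$, $p\in[-\pi,\pi]^d$, for the Fourier symbol of a translation invariant operator $O$. For fields, $|\cdot|$ is the $\ell^2$ norm. The next lemma, proved in Appendix A, supplies $G$ with faces.

**Lemma 4.1.** *There are translation invariant, finite range integer operators $d_1,d_2$ with $d_1d_0=0$ and $d_2d_1=0$, and a constant $r_0$, such that the following hold.*

*(a) If $\omega$ is integer-valued and finitely supported on $\mathbb Z^d$, and $d_2\omega=0$, then $\omega=d_1a$ for an integer field $a$. Here $\|a\|_\infty\le C\|\omega\|_1$, and $a$ is supported within distance $r_0$ of the smallest box containing $\operatorname{supp}\omega$.*

*(b) For $p\neq0$, the map $d_0(p)$ is injective, $\ker d_1(p)=\operatorname{Ran}d_0(p)$, and the nonzero singular values of $d_0(p)$ and $d_1(p)$ are at least $|p|/C$. Moreover, $\ker d_1(0)/\operatorname{Ran}d_0(0)$ has dimension $d$.*

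*(c) If $\omega$ on $\mathbb T$ has an integer primitive under $d_1$, then it has one with $|a|\le C\ell|\omega|+C\ell^{d/2}$.*

Fix $\theta_1\in(\theta,1)$ and $\delta\in(0,\frac13]$ with $\theta_1(1+5\delta)\le1$. View $c$ as a diagonal matrix and put $R=c^{-1/2}d_1^*$ and $S=c^{1/2}d_0$. Then $S^*R=0$. For a symmetric $m\times m$ matrix $Q$ with $\|Q-1\|\le\delta$, let
$$
\Delta_1=Q^{1/2}RR^*Q^{1/2},\qquad\Delta=\Delta_1+Q^{-1/2}SS^*Q^{-1/2}.
$$
The two summands of $\Delta$ have orthogonal ranges, and $\Delta(p)\ge|p|^2/C$ by Lemma 4.1(b).

On $\mathbb T$, the space $\mathcal H=Q^{-1/2}\ker\Delta$ thus consists of constant fields and has dimension $d$. We have $\ker S^*=\operatorname{Ran}R\oplus\mathcal H$, orthogonally for $(\cdot,Q\,\cdot)$. Let $\mathcal C$ and $\mathcal P$ be the covariances of the Gaussian measures with density proportional to $e^{-(\eta,Q\eta)/2}$ on $\operatorname{Ran}R$ and on $\mathcal H$, respectively.

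Let $\Lambda$ bound all the operators $\Delta$ and the lattice Laplacian $\nabla^*\nabla$. Fix $\gamma>0$ with
$$
\gamma\Lambda\le1,\qquad\gamma\|R\|^2\le\min\{\delta,\,1/(4\kappa+4)\}.\tag{4.1}
$$
With $s=4d$ and $t=\Lambda\sin^2\vartheta$, set
$$
v_j(t)=\prod_{0\le i<j}\cos^{4s}(2^i\vartheta)=\Big(\frac{\sin2^j\vartheta}{2^j\sin\vartheta}\Big)^{4s}.
$$
This is a polynomial in $t$ of degree at most $2s2^j$, and $v_j(0)=1$. On $[0,\Lambda]$ it decreases in $j$ and is at most $C(1+4^jt)^{-2s}$. It is at least $1/C$ when $4^jt\le\Lambda$.

Let $L=2^J$. Define $\mathcal C_0=\gamma RR^*$ and
$$
\begin{aligned}
\mathcal C_{k+1}&=Q^{-1/2}\big[(1-\gamma t)(v_{Jk}-v_{J(k+1)})\big](\Delta_1)\,Q^{-1/2},\\
\mathcal C_{>k}&=Q^{-1/2}\big[(1-\gamma t)v_{Jk}\mathbf 1_{t>0}\big](\Delta_1)\,Q^{-1/2}.
\end{aligned}
$$
Then $\mathcal C=\mathcal C_0+\dots+\mathcal C_k+\mathcal C_{>k}$. We denote the corresponding Gaussian fields by $\zeta_k$ and $\zeta_{>k}$.

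The polynomial defining $\mathcal C_k$ has the form $t\,g(t)$ with $g\ge0$ on $[0,\Lambda]$. Consequently $\zeta_k=R\varphi_k$ for a Gaussian *potential* $\varphi_k$, whose covariance $g(R^*QR)$ has range at most $CL^k$.

To define the weights, put
$$
\begin{gathered}
V_k=Q^{-1/2}v_{Jk}(\Delta)Q^{-1/2},\qquad
\mathcal G_k=(1-4^{-s})\sum_{i\ge0}4^{-si}v_{(Jk-i)_+}(\nabla^*\nabla),\\
\Gamma_k=(1+\delta)V_k+\delta\mathcal G_k.
\end{gathered}
$$
Functional calculus gives $\mathcal C_{k+1}\le V_k-V_{k+1}$ and
$$
\mathcal C_{>k}+\mathcal P\le V_k,\qquad\Gamma_{k+1}\le\Gamma_k-\mathcal C_{k+1},\qquad\Gamma_0\le1+4\delta.\tag{4.2}
$$
The bounds on $v_j$ give, uniformly in $L$,
$$
V_k(p)\le C(1+L^k|p|)^{-4s},\qquad\mathcal G_k(p)\asymp\Gamma_k(p)\asymp(1+L^k|p|)^{-2s}.\tag{4.3}
$$
For the lower bound, keep the first term of $\mathcal G_k$ with $4^{Jk-i}t\le\Lambda$.

Finally, fix a power of two $b$, independent of $L$, with two properties. First, $b/16$ exceeds $d$, $r_0$ and the ranges of $d_0,d_1,d_2$. Second, $\Gamma_k$, $\mathcal C_k$ and the covariance of $\varphi_k$ have range at most $bL^k/2$.

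### 4.2. Polymers, ideal Hamiltonians and norms

We work both on $\mathbb Z^d$ and on $\mathbb T$. On $\mathbb T$ the last scale $n$ is defined by $bL^n\le\ell/8<bL^{n+1}$.

A *$k$-block* is a cube $x+[0,bL^k)^d$ with $x\in bL^k\mathbb Z^d$. Blocks *touch* if their $\ell^\infty$-distance is at most one. A *$k$-polymer* is a finite, nonempty, connected union of $k$-blocks. For a union of blocks $X$, let $|X|$ be the number of blocks and $X^+$ its $bL^k/4$-neighbourhood. A polymer on $\mathbb T$ is *short* if $X^+$ lies in a box of side $\ell/4$. On $\mathbb Z^d$ all polymers are short.

An *activity* $K$ assigns to each polymer a $C^3$ function $K(X,\eta)$ of an arbitrary real field $\eta$, subject to two conditions.

**(L1)** $K(X,\eta+R\varphi)=K(X,\eta)$ whenever $\varphi=0$ on $X^+$.

**(L2)** If $X$ is short, $K(X,\eta)$ depends only on $\eta$ in the smallest box containing $X^+$.

Activities on $\mathbb Z^d$ and on the tori are *consistent* if the former is covariant under block translations and the latter agree with it on short polymers. We set
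$$
Z(K,\eta)=\sum_{\mathcal X}\prod_{X\in\mathcal X}K(X,\eta),
$$
where $\mathcal X$ runs over families of mutually non-touching polymers of $\mathbb T$, including the empty family.

Define $|\psi|_k^2=(\psi,\Gamma_k^{-1}\psi)$. For a finite set $Y$, define
$$
\|\eta\|_{k,Y}^2=\big(\eta|_Y,(\Gamma_k|_Y)^{-1}\eta|_Y\big)=\min\{|\psi|_k^2:\psi=\eta\text{ on }Y\}.
$$
By (4.3) and Cauchy–Schwarz in Fourier space,
$$
|\psi|_k^2\asymp\sum_{|\alpha|\le s}L^{2k|\alpha|}|\nabla^\alpha\psi|^2,\qquad
\|\nabla^\alpha\psi\|_\infty\le CL^{-k(d/2+|\alpha|)}|\psi|_k\quad(|\alpha|\le2d).\tag{4.4}
$$
The weight of a union of blocks is $w_k^X(\eta)=\exp(\frac12\|\eta\|_{k,X^+}^2)$. The norms are
$$
|F|_{k,\eta}=\sum_{j=0}^3\frac1{j!}\sup_{|\psi|_k\le1}|D^jF(\eta)(\psi,\dots,\psi)|,\qquad
\|K\|_k=\sup_{X,\eta}A^{|X|}\frac{|K(X)|_{k,\eta}}{w_k^X(\eta)}.
$$

An *ideal Hamiltonian* is an activity supported on single blocks, of the form
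$$
H(B,\eta)=\sum_{x\in B}\Big(\lambda+\sum_{|\alpha|\le d/2}h_\alpha\cdot\nabla^\alpha\eta(x)+\tfrac12\eta(x)\cdot q\,\eta(x)\Big),
$$
with real coefficients and $q$ symmetric. We identify $H$ with its coefficients and put
$$
\|H\|_{k,0}=L^{kd}|\lambda|+\sum_\alpha L^{k(d/2-|\alpha|)}|h_\alpha|+\|q\|.
$$
By (4.4), $|H(B)|_{k,\eta}\le C\|H\|_{k,0}(1+\|\eta\|_{k,B^+})^2$. Hence $\|H\|_k\le C_L\|H\|_{k,0}$.

### 4.3. The initial activity

Given an ideal Hamiltonian $H_0$, let $Q=1+q$. Let $-u$ be the orthogonal projection of its coefficient $h_0\in\mathbb R^m$ onto $\ker S(0)^*$. Introduce $\eta$ by
$$
M=M(\eta)=\mu+(Nc)^{1/2}(u+\eta).\tag{4.5}
$$
The admissible integer flows correspond to a shifted lattice $\mathcal L\subset\ker S^*$. It is nonempty because $G_\ell$ is connected. Let $\nu$ be the probability measure with weights proportional to $e^{-(\bar\eta,Q\bar\eta)/2}$ on the projection of $\mathcal L$ to $\mathcal H$.

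**Proposition 4.2.** *Let $\rho$ be small, $\varepsilon_0\le\rho^2$ and $N\ge N_0(\rho)$. For $\|H_0\|_{0,0}\le\rho$ there are consistent real activities $K_0$ with $\|K_0-H_0\|_0\le C_L\rho^2$ such that, for every real field $F$,*
$$
\sum_{\eta\in\mathcal L}e^{(F,\eta)}\prod_eW_e(M_e)=\mathrm{const}\cdot e^{(F,\mathcal CF)/2}\int\nu(d\bar\eta)\,e^{(F,\bar\eta)}\,\mathbb E\,Z(K_0,\bar\eta+\mathcal CF+\zeta_{>0}).\tag{4.6}
$$
*The constant is positive and independent of $F$. On $\mathbb Z^d$, the derivatives $D^jK_0(X,\eta)$, $j\le3$, are jointly continuous in $(H_0,\eta)$.*

### 4.4. The renormalisation transformation and its key properties

Call a $k$-polymer *small* if $|X|\le2^{d+2}$, and *large* otherwise. For small $X$, let $\pi(X)$ be the $(k+1)$-block containing the lexicographically first block of $X$. For large $X$, let $\pi(X)$ be the union of the $(k+1)$-blocks meeting $X$. For $L$ large,
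$$
\pi(X)\text{ is connected}\quad\text{and}\quad X^+\subset\pi(X)^+.\tag{4.7}
$$
For a $(k+1)$-polymer $U$ define
$$
(T_kK)(U,\eta)=\sum_{\mathcal X:\ \bigcup_{X\in\mathcal X}\pi(X)=U}\mathbb E\prod_{X\in\mathcal X}K(X,\eta+\zeta_{k+1}),\tag{4.8}
$$
again summing over non-touching families.

**Proposition 4.3.** *The map $T_k$ preserves (L1), (L2), reality and consistency, and*
$$
\mathbb E\,Z(K,\eta+\zeta_{k+1})=Z(T_kK,\eta).\tag{4.9}
$$
*There are linear maps $\mathbf A_k,\mathbf B_k$ with values in the ideal Hamiltonians such that*
$$
\|\mathbf A_k^{-1}H\|_{k,0}\le C\|H\|_{k+1,0},\qquad\|\mathbf B_kI\|_{k+1,0}\le C_L\|I\|_k.
$$
*The value $\mathbf B_kI$ depends only on $I$ on small polymers. For consistent $I$ with $\|H\|_{k,0}+\|I\|_k\le1/C_L$,*
$$
\|T_k(H+I)-\mathbf A_kH-\mathbf B_kI\|_{k+1}\le CL^{-1/2}\|I\|_k+C_L(\|H\|_{k,0}+\|I\|_k)^2.\tag{4.10}
$$

### 4.5. Fine tuning

Write $\epsilon_k=L^{-k/4}$.

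**Proposition 4.4.** *For $L$ large and $\rho$ small there is $H_0$, independent of $\ell$, with $\|H_0\|_{0,0}\le\rho$ and the following property. On every torus, the activities $K_{k+1}=T_kK_k$ satisfy $\|K_k\|_k\le C_L\rho\,\epsilon_k$ for $k\le n$.*

### 4.6. Proof of the Gaussian limit in Theorem 2.2

Take $H_0$ from Proposition 4.4. The torus has at most $(8L)^d$ blocks of scale $n$, so
$$
|Z(K_n,\eta)-1|\le C_L\epsilon_n\,e^{|\eta|_n^2/2}.
$$
By (4.2), $\Gamma_n-\mathcal C_{>n}\ge(1+\delta)\mathcal P+\delta\mathcal G_n$. Combine this with Lemma 5.1 below and the formula $(\psi,\Gamma^{-1}\psi)=\sup_f\,[2(f,\psi)-(f,\Gamma f)]$. For $\bar\eta\in\mathcal H$ and any field $\chi$, we get
$$
\mathbb E\,e^{|\bar\eta+\chi+\zeta_{>n}|_n^2/2}\le C_L\exp\Big(\frac{(\bar\eta,Q\bar\eta)}{2(1+\delta)}+C|\chi|_n^2\Big).\tag{4.11}
$$

Let $F(x)=\ell^{-d/2}\mathbf f(x/\ell)$ with $\mathbf f$ smooth and $\mathbb R^m$-valued. Since $\mathcal C$ is a bounded multiplier, $|\mathcal CF|_n$ stays bounded as $\ell\to\infty$. Insert (4.9) into (4.6), apply (4.11), and evaluate the $\nu$-integral by Lemma B.2. For $F=0$ the integral in (4.6) tends to $1$, so $P_\ell$ is well defined for large $\ell$. In general we obtain
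$$
E_\ell\,e^{(F,\eta)}=\exp\big(\tfrac12(F,(\mathcal C+\mathcal P)F)\big)+o(1).\tag{4.12}
$$
By Lemma B.1 and dominated convergence, the exponent converges. For $\mathbf f_i=\sqrt{Nc_i}\,\tau_i\cdot f$ its limit is the right side of (I). Convergence of Laplace transforms also gives $E_\ell(F,\eta)\to0$, so centring has no effect. This proves (I). ∎

## 5. Properties of the Norms

The norm $|\cdot|_{k,\eta}$ is submultiplicative, and it decreases in $k$ by (4.2). The seminorm $\|\eta\|_{k,Y}$ increases with $Y$. If $X$ and $X'$ do not touch, then $\Gamma_k$ does not couple $X^+$ to $X'^+$. Hence $w_k^Xw_k^{X'}=w_k^{X\cup X'}$.

**Lemma 5.1.** *Let $X$ be a finite union of $k$-blocks and $Y=X^+$. Let $\zeta$ be a centred Gaussian field with covariance $\mathcal D\le V_k$. Then*
$$
\mathbb E\,w_k^X(\eta+\zeta)\le C^{|X|}\exp\Big(\tfrac12\big(\eta|_Y,((\Gamma_k-\mathcal D)|_Y)^{-1}\eta|_Y\big)\Big).
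$$
*The quadratic form on the right is at most $C\|\eta\|_{k,Y}^2$. For $\mathcal D=\mathcal C_{k+1}$ it is also at most $\|\eta\|_{k+1,Y}^2$.*

*Proof.* Gaussian integration gives the stated exponential times $\det(1-B)^{-1/2}$, where $B=(\Gamma_k|_Y)^{-1}\mathcal D|_Y$. The eigenvalues of $B$ lie in $[0,(1+\delta)^{-1}]$. So this factor is at most $e^{C\operatorname{tr}B}$, and $\operatorname{tr}B=\mathbb E\|\zeta\|_{k,Y}^2$.

Choose a cutoff $\chi$ equal to $1$ on $Y$, supported within distance $CL^k$ of $Y$, with $|\nabla^\alpha\chi|\le CL^{-k|\alpha|}$. By (4.3), $\mathbb E|\nabla^\alpha\zeta(x)|^2\le CL^{-k(d+2|\alpha|)}$ for $|\alpha|\le s$. Hence $\operatorname{tr}B\le\mathbb E|\chi\zeta|_k^2\le C|X|$ by (4.4).

The last two claims follow from $\mathcal D\le\Gamma_k/(1+\delta)$ and from (4.2). ∎

The same computation bounds $\mathbb E\,w_k^X(\eta+\zeta)^{1+\delta/2}$, uniformly in $Q$ and locally uniformly in $\eta$. This uniform integrability justifies differentiating and taking limits under the expectations below.

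**Lemma 5.2.** *Let $Y$ be a box of side at most $CL^k$. For $0\le j\le d$, let $P_j\psi$ be the discrete Taylor polynomial of degree less than $j$ at a point of $Y$, with $P_0=0$. Then*
$$
\|\psi-P_j\psi\|_{k,Y}\le CL^{-d/2-j}|\psi|_{k+1}.
$$

*Proof.* Let $|\psi|_{k+1}=1$. For $|\alpha|\le2d$, Taylor's formula and (4.4) at scale $k+1$ give
$$
L^{k|\alpha|}|\nabla^\alpha(\psi-P_j\psi)(x)|\le CL^{-kd/2}L^{-d/2-j}
$$
within distance $CL^k$ of $Y$. For $2d<|\alpha|\le s$ the polynomial drops out, and $L^{k|\alpha|}|\nabla^\alpha\psi|\le CL^{-2d}$ in $\ell^2$. Multiply $\psi-P_j\psi$ by a cutoff and use (4.4). ∎

**Lemma 5.3.** *Let $U$ be a $(k+1)$-block and $Y\subset U^+$ a box of side at most $CL^k$. Let $F$ depend only on $\eta|_Y$, with $|F|_{k,\eta}\le\exp(C\|\eta\|_{k,Y}^2)$ and $F(0)=0$. For large $L$ the following hold.*

*(a) If $DF(0)$ vanishes on polynomial fields of degree at most $d/2$, and $D^2F(0)$ vanishes on pairs of constant fields, then $|F|_{k+1,\eta}\le CL^{-d-1/2}w_{k+1}^U(\eta)$.*

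*(b) If $DF(0)$ vanishes on constant fields, then $|F|_{k+1,\eta}\le CL^{-d/2-1}w_{k+1}^U(\eta)$.*

*Proof.* Put $t=\|\eta\|_{k+1,U^+}$. Replacing $\eta$ by its minimal extension from $U^+$, we may assume $|\eta|_{k+1}=t$. Since $F$ depends only on $\eta|_Y$, directions at scale $k$ can be measured by $\|\cdot\|_{k,Y}$. Lemma 5.2 with $j=0$ then shows that, on the segment from $0$ to $\eta$, the derivative $D^iF$ has $|\cdot|_{k+1}$-norm at most $CL^{-id/2}e^{t^2/4}$ for $i\le3$.

In case (a), subtract Taylor polynomials from the directions. Lemma 5.2 gives
$$
\|DF(0)\|\le CL^{-d/2-\lfloor d/2\rfloor-1},\qquad\|D^2F(0)\|\le CL^{-d-1}.
$$
Taylor's formula for $F$, $DF$ and $D^2F$ now yields $|F|_{k+1,\eta}\le CL^{-d-1/2}(1+t)^3e^{t^2/4}$. This proves (a).

In case (b), $\|DF(0)\|\le CL^{-d/2-1}$, and we expand only to first order. ∎

## 6. Construction of the Initial Activity

We prove Proposition 4.2.

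**Step 1. Poisson summation.** Let $\tilde H$ be $H_0$ with $\lambda$ replaced by $\lambda-\frac12\mathbb E[\zeta_0(0)\cdot q\,\zeta_0(0)]$. Define
$$
1+f_B(\eta)=e^{\tilde H(B,\eta)}\prod_{x\in B,\,i}\big(1+\mathcal K_i(u_i+\eta_i(x))\big),\qquad\Psi=\prod_B(1+f_B),
$$
where $B$ runs over the $0$-blocks. The terms of $\tilde H$ with $\alpha\ne0$ sum to zero on $\mathbb T$. Also $h_0+u\in\operatorname{Ran}S(0)$ is orthogonal to $\ker S^*$. Therefore, on $\mathcal L$,
$$
\prod_eW_e(M_e)=\mathrm{const}\cdot e^{-(\eta,Q\eta)/2}\,\Psi(\eta).
$$

Fix the projection $\bar\eta\in\mathcal H$. The corresponding flows form a coset of the lattice of integer fields in $\operatorname{Ran}d_1^*$. This lattice is a direct summand of the lattice of all integer fields. Its dual thus consists of the integer fields $a$ modulo $\ker d_1$, and is parametrised by the *vortex configurations* $\omega=d_1a$. We choose primitives $a_\omega$ in Step 2.

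If $O$ is a polynomial or the exponential of a linear form, Poisson summation gives
$$
\sum_{\eta\in\mathcal L}O(\eta)\prod_eW_e(M_e)=\mathrm{const}\int\nu(d\bar\eta)\sum_\omega\mathbb E\big[(e^{2\pi\mathrm i(a_\omega,M)}\,\Psi O)(\bar\eta+\zeta_{>0}+\zeta_0)\big].\tag{6.1}
$$
The functions involved are Schwartz functions, by (2.2) and the smallness of $\rho$. For $O=e^{(F,\eta)}$, we remove $O$ by translating the Gaussian field by $\mathcal CF$.

Write $\zeta_0=\sqrt\gamma R\xi$ with $\xi$ a white noise. It enters the phase as $2\pi\sqrt{\gamma N}(\omega,\xi)$. Shifting the contour in $\xi$ gives
$$
\begin{aligned}
&\sum_\omega\mathbb E\big[(e^{2\pi\mathrm i(a_\omega,M)}\Psi)(\eta+\zeta_0)\big]\\
&\qquad=\sum_\omega e^{-2\pi^2\gamma N|\omega|^2}\,e^{2\pi\mathrm i(a_\omega,M(\eta))}\,\mathbb E\,\Psi\big(\eta+\zeta_0+2\pi\mathrm i\gamma\sqrt NR\omega\big).
\end{aligned}\tag{6.2}
$$
It remains to write (6.2) as $Z(K_0,\eta)$.

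**Step 2. Polymer expansion.** Split $\omega$ into pieces, according to the connected components of the union of the blocks meeting $\operatorname{supp}\omega$. Each piece is annihilated by $d_2$. Call a piece *short* if its component is short, and *long* otherwise.

For short pieces, take primitives from Lemma 4.1(a), chosen covariant under translations and odd in $\omega$. The sum of the long pieces then has an integer primitive. Choose one by Lemma 4.1(c), again odd in $\omega$. Let $a_\omega$ be the sum of these primitives.

Let $X(\omega)$ consist of the blocks meeting $\operatorname{supp}\omega$, together with a fixed shortest chain of blocks from each long component to the block at the origin. A long component has at least $\ell/C$ blocks. Since $\omega$ is integer-valued,
$$
|X(\omega)|\le C|\omega|^2,\qquad|a_\omega|\le C|\omega|^C.\tag{6.3}
$$

Expand $\Psi=\sum_{\mathcal B}\prod_{B\in\mathcal B}f_B$. Define $K_0(X)$ as the sum of the terms $(\omega,\mathcal B)$ of (6.2) with $X(\omega)\cup\mathcal B=X$.

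Every term factorises over the components of $X(\omega)\cup\mathcal B$, because $f_B$ involves $\xi$ and $\omega$ only in $B^+$. All long pieces lie in one component. Hence the restriction of $\omega$ to each component has an integer primitive, and different components are constrained only by not touching. Thus (6.2) equals $Z(K_0,\eta)$, which proves (4.6).

On $\mathbb Z^d$ we use the same definition, with finitely supported $\omega\in\ker d_2$. Consistency and (L2) hold by construction. Property (L1) follows from
$$
(a_\omega,(Nc)^{1/2}R\varphi)=\sqrt N(\omega,\varphi).
$$
Pairing $\omega$ with $-\omega$ shows that $K_0$ is real.

**Step 3. Bounds.** Let $|\cdot|_Y$ denote the $\ell^2(Y)$ norm. Fix $\delta'>0$ and take $\rho$ small. By (2.2) and Cauchy's estimates, for real fields $\eta$ and $y$,
$$
|f_B|_{0,\eta+\mathrm iy}\le C\rho\exp\Big(\tfrac\theta2|\eta|_B^2+\kappa|y|_B^2+\delta'\big(|\eta|_{B^+}^2+|y|_{B^+}^2\big)\Big).
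$$
The same bound holds for $f_B-\tilde H(B)$, with $\rho^2$ in place of $\rho$.

The sets $B^+$ have bounded overlap. For small $\delta'$, the product over $\mathcal B$ is therefore bounded by
$$
(C\rho)^{|\mathcal B|}\exp\big(\tfrac{\theta_1}2|\eta|_{X^+}^2+(\kappa+1)|y|^2\big).
$$
For $y=2\pi\gamma\sqrt NR\omega$, (4.1) gives $(\kappa+1)|y|^2\le\pi^2\gamma N|\omega|^2$. Since $\mathcal C_0\le\delta$ and $\theta_1^{-1}-\delta\ge1+4\delta\ge\Gamma_0$,
$$
\mathbb E\exp\big(\tfrac{\theta_1}2|\eta+\zeta_0|_{X^+}^2\big)\le C^{|X|}w_0^X(\eta).
$$
The phase has norm at most $(1+C\sqrt N|a_\omega|)^3$. By (6.3), for large $N$ the term $(\omega,\mathcal B)$ thus has norm at most
$$
C^{|X|}(C\rho)^{|\mathcal B|}e^{-\gamma N|\omega|^2}w_0^X(\eta).
$$

Now $|X|\le|\mathcal B|+C|\omega|^2$, and the sum of $e^{-|\omega|^2}$ over all $(\omega,\mathcal B)$ supported in $X$ is at most $C^{|X|}$. Hence any class of terms contributes to $\|K_0\|_0$ at most the supremum, over that class, of $(C_L\rho)^{|\mathcal B|}(C_Le^{-\gamma N})^{|\omega|^2}$.

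Take $e^{-\gamma N}\le\rho^2$. Then all terms except those with $\omega=0$ and $\mathcal B=\{B\}$ contribute at most $C_L\rho^2$. The excepted term equals $\mathbb E\tilde H(B,\eta+\zeta_0)=H_0(B,\eta)$, up to an error of the same order.

These bounds give absolute convergence of the sums above. They also give the asserted continuity, by dominated convergence. ∎

## 7. Linearisation of the Renormalisation Map

We prove Proposition 4.3.

**Step 1. The identity.** Sort a family $\mathcal X$ according to the components $U$ of $\bigcup\pi(X)$. By (4.7) and (L1), the factors belonging to $U$ depend on $\varphi_{k+1}$ only in $U^+$. The sets $U^+$ are more than $bL^{k+1}/2$ apart. So these factors are independent, and polymers belonging to different components automatically do not touch. This proves (4.9).

The inclusion in (4.7) also propagates (L1) and (L2). Only short polymers contribute to a short $U$. On a box of side $\ell/4$, the covariance $\mathcal C_{k+1}$ is the same on $\mathbb T$ as on $\mathbb Z^d$. This gives consistency.

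**Step 2. Large polymers and nonlinear terms.** A polymer $X$ is covered by a walk on blocks of length at most $2|X|$. Any $L$ consecutive positions of the walk meet at most $2^d$ blocks of the next scale. Thus, for large $X$ and $L\ge2^{d+3}$,
$$
|\pi(X)|\le2^d(1+2|X|/L)\le|X|/2.
$$

By Lemma 5.1, the term $\mathcal X$ in (4.8) has $|\cdot|_{k+1,\eta}$-norm at most
$$
w_{k+1}^U(\eta)\prod_{X\in\mathcal X}\big((C_1/A)^{|X|}\|K\|_k\big),
$$
with $C_1$ independent of $L$. A family is determined by its union, which lies in $U^+$. So there are at most $\Theta^{|U|}$ terms, where $\Theta=5^{(2L)^d}$. The base $5$ leaves room for the four labels used in Section 9.

Since $|U|\le\sum|\pi(X)|$, any class of families contributes to $\|T_kK\|_{k+1}$ at most the supremum, over that class, of
$$
\prod_{X\in\mathcal X}\Big((\Theta A)^{|\pi(X)|}(C_1/A)^{|X|}\|K\|_k\Big).
$$
Choose $A=C_1^2\Theta L^{d+1}$. A large polymer then gives a factor at most $L^{-d-1}\|K\|_k$. A small one gives at most $C_1\Theta\|K\|_k$.

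Consequently, single large polymers contribute at most $L^{-d-1}\|I\|_k$. Families of two or more polymers contribute at most $C_L\|K\|_k^2$, provided $\|K\|_k\le1/C_L$. These bounds also hold for complex activities.

**Step 3. Single small polymers.** The contribution of $H$ is exactly the ideal Hamiltonian $\mathbf A_kH$ obtained by adding $\frac12\mathbb E[\zeta_{k+1}(0)\cdot q\,\zeta_{k+1}(0)]$ to $\lambda$. This shift is at most $CL^{-kd}\|q\|$, which proves the bound on $\mathbf A_k^{-1}$.

For a $k$-block $B$, let $F_B(\eta)$ be the sum of $\mathbb E\,I(X,\eta+\zeta_{k+1})$ over the small $X$ with first block $B$. By (L2), it depends only on $\eta$ in a box $Y\subset\pi(B)^+$ of side $CL^k$. By Lemma 5.1,
$$
|F_B|_{k,\eta}\le CA^{-1}\|I\|_k\exp(C\|\eta\|_{k,Y}^2).
$$
Define $\mathbf B_kI$ by requiring that $F_B-(\mathbf B_kI)(B)$ satisfy the vanishing conditions of Lemma 5.3(a).

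The value at $0$ determines $\lambda$, and the second derivative on constants determines $q$. To find the $h_\alpha$, test with the monomials $\binom{x-x_B}{\alpha}$, where $x_B$ is the corner of $B$. Their $\|\cdot\|_{k,Y}$-norms are at most $CL^{k(d/2+|\alpha|)}$. The sum $\sum_{x\in B}\nabla^{\alpha'}\binom{x-x_B}{\alpha}$ vanishes unless $\alpha'\le\alpha$. It equals $(bL^k)^d$ for $\alpha'=\alpha$, and is $O(L^{k(d+|\alpha|-|\alpha'|)})$ in general. The system is therefore triangular, and its unique solution satisfies
$$
\|\mathbf B_kI\|_{k,0}\le CA^{-1}\|I\|_k.
$$
By consistency, the solution does not depend on $B$.

Apply Lemma 5.3(a) to each of the $L^d$ blocks $B$ in a $(k+1)$-block. The differences $F_B-(\mathbf B_kI)(B)$ contribute at most $CL^dL^{-d-1/2}\|I\|_k$. Together with Step 2, this proves (4.10). ∎

## 8. Fine Tuning of the Initial Conditions

We prove Proposition 4.4, starting on $\mathbb Z^d$. Let
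$$
\mathcal Y=\{(H_k)_{k\ge0}:\ \|H_k\|_{k,0}\le\rho\epsilon_k\text{ for all }k\}.
$$
This set is convex, and it is compact in the product topology.

For a point of $\mathcal Y$, the component $H_0$ determines $Q$, the maps $T_k$, and $I_0=K_0-H_0$. Define
$$
I_{k+1}=T_k(H_k+I_k)-\mathbf A_kH_k-\mathbf B_kI_k,\qquad H_k'=\mathbf A_k^{-1}(H_{k+1}-\mathbf B_kI_k).
$$
For $L$ large and then $\rho$ small, Proposition 4.2 and (4.10) give by induction
$$
\|I_k\|_k\le\rho^{3/2}\epsilon_k.\tag{8.1}
$$
It follows that
$$
\|H_k'\|_{k,0}\le(CL^{-1/4}\rho+C_L\rho^{3/2})\epsilon_k\le\rho\epsilon_k.
$$
Thus $(H_k)\mapsto(H_k')$ maps $\mathcal Y$ into itself.

This map is continuous. Indeed, (4.8) is a finite sum of finite-dimensional Gaussian integrals, whose covariances are continuous in $Q$. By induction and the uniform integrability noted after Lemma 5.1, the derivatives $D^jI_k(X,\eta)$, $j\le3$, are jointly continuous in $\eta$ and $H_0,\dots,H_k$. Hence each $H_k'$ is continuous.

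The Schauder–Tychonoff theorem gives a fixed point. There $H_{k+1}=\mathbf A_kH_k+\mathbf B_kI_k$, so $K_k=H_k+I_k$ satisfies $K_{k+1}=T_kK_k$.

On a torus, start from the same $H_0$ and subtract the same $H_k$ from the torus activities. The remainders agree with $I_k$ on short polymers, so they have the same image under $\mathbf B_k$. Therefore (4.10) gives (8.1) for them too, for $k\le n$. ∎

## 9. Dipolar Correlations

We prove (II), which completes the proofs of Theorems 2.2 and 2.1. Fix $x,y$ with $r=|x-y|_\infty\ge4b$, and fix indices $i,j$. Let $k_0$ be the largest $k$ with $4bL^k\le r$. Below, $o(1)$ refers to $\ell\to\infty$, and the constants in $O(\cdot)$ may depend on $L$.

**Step 1. Insertions.** In (6.1) take
$$
O=\big(1+\sigma(\eta_i(x)-a)\big)\big(1+\sigma'(\eta_j(y)-a')\big),\qquad\sigma^2=\sigma'^2=0,
$$
with real $a,a'$ to be chosen. Expand as in Section 6, adding the block of each inserted factor to the support. The activity becomes
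$$
K_0+\sigma K_0^x+\sigma'K_0^y+\sigma\sigma'K_0^{xy}.
$$
Here $K^x$ is supported on polymers with $x\in X^+$, and similarly for $K^y$ and $K^{xy}$. Step 3 of Section 6 gives $\|K_0^{xy}\|_0\le C_L(1+|a|)(1+|a'|)$. It also shows that $K_0^x$ equals $\eta_i(x)-a$ on the block of $x$, up to an error of norm $C_L\rho(1+|a|)$.

Label polymers by the summand they carry. We modify $\pi$ by sending small polymers labelled $x$ or $xy$ to the $(k+1)$-block of $x$, and those labelled $y$ to that of $y$. Then (4.7) still holds, so Steps 1 and 2 of Section 7 remain valid. The bulk activities $K_k$ are unchanged.

Apply Cauchy's estimates to the bound on the nonlinear terms. This gives
$$
\begin{aligned}
K_{k+1}^x&=\mathbf LK_k^x+O\big(\rho\epsilon_k\|K_k^x\|\big),\\
K_{k+1}^{xy}&=\mathbf LK_k^{xy}+\mathbf Q(K_k^x,K_k^y)+O\big(\rho\epsilon_k(\|K_k^{xy}\|+\|K_k^x\|\|K_k^y\|)\big).
\end{aligned}\tag{9.1}
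$$
Here $\mathbf L$ collects the one-polymer terms, and $\mathbf Q$ the two-polymer terms with labels $x$ and $y$. The errors consist of the terms containing a bulk polymer.

We have $\|\mathbf Q\|\le C_L$. Only boundedly many small polymers have $x\in X^+$, so $\|\mathbf L\|\le C$. On large polymers, $\mathbf L$ has norm at most $L^{-d-1}$.

**Step 2. One insertion.** Write $K_k^x=H_k^x+I_k^x$, where $H_k^x=\lambda_k+l_k\cdot\eta(x)$ is supported on the $k$-block of $x$. Start with $\lambda_0=-a$ and $l_0=e_i$.

Let $F_k$ be the sum of $\mathbb E\,I_k^x(X,\cdot+\zeta_{k+1})$ over small $X$. Put $\lambda_{k+1}=\lambda_k+F_k(0)$, and let $l_{k+1}-l_k$ be the restriction of $DF_k(0)$ to constant fields. Lemma 5.3(b) and (9.1) give
$$
\begin{aligned}
|\lambda_{k+1}-\lambda_k|+L^{-kd/2}|l_{k+1}-l_k|&\le C\|I_k^x\|,\\
\|I_{k+1}^x\|&\le CL^{-d/2-1}\|I_k^x\|+C_L\rho\epsilon_k\|K_k^x\|.
\end{aligned}
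$$

Suppose that $\lambda_n=0$, and put $m_*=\max_{k\le n}L^{kd/2}\epsilon_k^{-1}\|I_k^x\|$. Then
$$
|\lambda_k|\le Cm_*L^{-kd/2}\epsilon_k,\qquad|l_n-l_k|\le Cm_*\epsilon_k.
$$
In particular $|a|\le Cm_*$. The recursion and the initial bound now give
$$
m_*\le CL^{-3/4}m_*+C_L\rho(|l_0|+m_*),
$$
so $m_*\le|l_0|$.

The same estimate applies to the insertion of the constant $-a$ alone, for which $l_0=0$. In that case $\lambda_n=0$ forces $a=0$. Hence the affine map $a\mapsto\lambda_n$ has nonzero slope, and we may choose $a$ with $\lambda_n=0$. We obtain $|a|\le C$ and
$$
\|K_k^x\|=O(L^{-kd/2}),\qquad|\lambda_k|+\|I_k^x\|=O(L^{-kd/2}\epsilon_k),\qquad l_k=l_n+O(\epsilon_k).\tag{9.2}
$$
Choose $a'$ in the same way, with coefficients $l_k'$.

**Step 3. Identification of $l_n$.** For $v\in\mathcal H$, let $E^v$ denote expectation under $P_\ell$ tilted by $\exp(\ell^{-d/2}(v,Q\eta))$. In (6.1), this tilt changes only $\nu$.

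At scale $n$, the coefficient of $\sigma$ in $Z$ is $l_n\cdot\eta(x)+O(\ell^{-d/2}\epsilon_n)e^{|\eta|_n^2/2}$. By (4.11) and Lemma B.2,
$$
\ell^{d/2}E^v[\eta_i(x)-a]=l_n\cdot v+o(1).\tag{9.3}
$$
By translation invariance, we may replace $\eta_i(x)$ here by its spatial average. Then (4.12) for constant $\mathbf f$, together with $(\mathcal C+\mathcal P)Qv=v$, gives
$$
\ell^{d/2}\big(E^v\eta_i(x)-E^0\eta_i(x)\big)\to v_i.
$$
Hence $(l_n-e_i)\cdot v\to0$ for every $v\in\mathcal H$. The same holds for $l_n'-e_j$.

**Step 4. Two insertions.** For $k<k_0$, no small polymer has both $x$ and $y$ in $X^+$. Moreover $\mathbf Q(H_k^x,H_k^y)=0$, because the $(k+1)$-blocks of $x$ and $y$ do not touch. By (9.1) and (9.2), for small $\rho$,
$$
\|K_{k+1}^{xy}\|\le2L^{-d-1}\|K_k^{xy}\|+O(L^{-kd}\epsilon_k).
$$
Thus $\|K_{k_0}^{xy}\|=O(r^{-d-1/4})$. For $k\ge k_0$, (9.1) gives $\|K_k^{xy}\|=O(C^{k-k_0}r^{-d})$.

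Let $\langle\cdot\rangle_k$ be expectation over $\eta=\bar\eta+\zeta_{>k}$, with $\bar\eta\sim\nu$. The weight $w_k^X$ is a positive mixture of exponentials of linear forms. So Lemma B.2, (4.2) and Lemma 5.1 give $\langle w_k^X\rangle_k\le2C^{|X|}$. There are at most $C^t$ polymers with $t$ blocks and $x\in X^+$. Since $A$ is large, sums of expectations of labelled activities are therefore bounded by a constant times their norms. Set
$$
\mathcal S_k=\sum_XK_k^{xy}(X)+\sum_{X,X'\text{ not touching}}K_k^x(X)K_k^y(X').
$$

Apply (4.9) with the bulk activity set to zero. It shows that $\langle\mathcal S_{k+1}\rangle_{k+1}$ and $\langle\mathcal S_k\rangle_k$ differ only through the errors in (9.1). Their difference is thus $O(\epsilon_kC^{k-k_0}r^{-d})$. For large $L$, these differences sum over $k\ge k_0$ to $O(r^{-d-1/4})$.

At scale $n$, the coefficient of $\sigma\sigma'$ in $Z$ differs from $\mathcal S_n$ by terms of expectation $O(\epsilon_nC^{n-k_0}r^{-d})=o(1)$. The normalisation tends to $1$. Using also (9.3) with $v=0$, and then (9.2), we obtain
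$$
\begin{aligned}
\operatorname{Cov}_\ell(\eta_i(x),\eta_j(y))&=\langle\mathcal S_{k_0}\rangle_{k_0}+O(r^{-d-1/4})+o(1)\\
&=l_n\cdot\mathcal C_{>k_0}(x-y)\,l_n'+O(r^{-d-1/4})+o(1).
\end{aligned}
$$

By the finite range property, $\mathcal C_{>k_0}(x-y)=\mathcal C(x-y)$. As $\ell\to\infty$, this Riemann sum converges to the kernel on $\mathbb Z^d$. By Lemma B.1, that kernel is $O(r^{-d-1})$ plus a dipolar matrix whose rows and columns lie in $\mathcal H$. Step 3 lets us replace $l_n,l_n'$ by $e_i,e_j$ in the dipolar term. Rescaling by (4.5) gives (II). ∎

## Appendix A. Faces of a Periodic Graph

We prove Lemma 4.1. The integer chains on vertices and edges of $G$ form finitely generated free modules $C_0,C_1$ over the Noetherian ring $\mathbb Z[\mathbb Z^d]$. Since $G$ is connected, $C_1\to C_0\to\mathbb Z\to0$ is exact. Extend it to a resolution by finitely generated free modules, and let $d_1,d_2,\dots$ be the transposes of the further maps.

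The cubical chain complex of $\mathbb Z^d$ is another free resolution of $\mathbb Z$. Any two free resolutions are chain homotopy equivalent [Bro, Chapter I, §7]. Transposing, we obtain a homotopy equivalence $\mathsf g$ from our cochains to the cubical ones, a homotopy inverse $\mathsf f$, and an operator $\mathsf h$ with
$$
1=\mathsf f\mathsf g+\mathsf d\mathsf h+\mathsf h\mathsf d.\tag{A.1}
$$
Here $\mathsf d$ denotes the differential in each degree. All these operators are translation invariant, integer and of finite range.

(a) On finitely supported cochains of $\mathbb Z$, the operator
$$
(\mathsf s\omega)(x)=\sum_{y<x}\omega(y)-\mathbf 1_{x>x_0}\sum_y\omega(y)
$$
is a homotopy from the identity to a map $\mathsf p$. This map vanishes in degree $0$ and sends $\omega$ to $(\sum\omega)\delta_{x_0}$ in degree $1$.

On $\mathbb Z^d$, the sum $\sum_j\pm\,\mathsf p^{\otimes(j-1)}\otimes\mathsf s\otimes1$ is then a homotopy from the identity to $\mathsf p^{\otimes d}$, which vanishes in degree $2<d$. This homotopy preserves supports in boxes containing the base point, and it is bounded from $\ell^1$ to $\ell^\infty$. It gives a primitive $a'$ of $\mathsf g\omega$. By (A.1), $a=\mathsf fa'+\mathsf h\omega$ has the required properties.

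(b) The cubical differential has as its symbol the exterior product with $(e^{\mathrm ip_j}-1)_j$. For $p\ne0$ it has a contracting homotopy of norm at most $C/|p|$. By (A.1), so does our complex. This gives exactness and the bound on singular values. At $p=0$ the cubical differential vanishes, so the first cohomology has dimension $d$.

(c) By (b), there is a real primitive of norm at most $C\ell|\omega|$. It differs from a given integer primitive by an element of $\ker d_1$. Again by (b), this kernel is spanned by the gradients $d_0\delta_v$ and a fixed finite set of constant integer fields. Rounding the coefficients to integers changes each entry by at most $C$. ∎

## Appendix B. The Reference Measure

Put $\Xi=Nc^{1/2}Q^{-1}c^{1/2}$. The operator $\mathcal C+\mathcal P$ is the covariance of a Gaussian field conditioned on $S^*\eta=0$. Hence $Nc^{1/2}(\mathcal C+\mathcal P)c^{1/2}$ has the symbol
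$$
\mathfrak c(p)=\Xi-\Xi\,d_0(p)\big(d_0(p)^*\Xi\,d_0(p)\big)^{+}d_0(p)^*\Xi,
$$
where $+$ denotes the pseudo-inverse.

For $z\in\mathbb R^d$, let $\phi_z$ minimise $\phi\cdot\Xi\phi$ over $\phi\in(\tau_i\cdot z)_i+\operatorname{Ran}d_0(0)$. Define $\Sigma$ and the $\beta_i$ by
$$
z\cdot\Sigma z=\phi_z\cdot\Xi\phi_z,\qquad\beta_i\cdot z=(\Xi\phi_z)_i.
$$
Minimality gives $\sum_i\tau_i\otimes\beta_i=\Sigma=\sum_{i,j}\mathfrak c_{ij}(0)\,\tau_i\otimes\tau_j$.

The field $\phi_z$ is the gradient on $G$ of a linear function of slope $z$ plus a periodic function. Since $G$ is connected, $\phi_z\neq0$ for $z\ne0$. So $\Sigma$ is positive definite. Also $d_1\phi_z=0$ and $d_0^*\Xi\phi_z=0$, which means that $(Nc)^{-1/2}\Xi\phi_z\in\mathcal H$.

**Lemma B.1.** *As $p\to0$,*
$$
\mathfrak c_{ij}(p)=\mathfrak c_{ij}(0)-\frac{(\beta_i\cdot p)(\beta_j\cdot p)}{p\cdot\Sigma p}+O(|p|).
$$
*The kernel of $\mathfrak c_{ij}$ on $\mathbb Z^d$ equals $(\beta_i\cdot\nabla)(\beta_j\cdot\nabla)g_\Sigma(x)+O(|x|^{-d-1})$.*

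*Proof.* Write $p=tz$ with $|z|=1$. Consider the vectors $d_0(p)\chi$, for $\chi$ in a basis of a fixed complement of the constants. Add to them $(\mathrm it)^{-1}$ times the gradient of the plane wave $y\mapsto e^{\mathrm ip\cdot y}$.

These vectors are analytic in $(t,z)$ through $t=0$. There they form a basis of $\operatorname{Ran}d_0(0)\oplus\mathbb C\phi_z$, and this sum is $\Xi$-orthogonal. For small $t>0$ they form a basis of $\operatorname{Ran}d_0(p)$. So the $\Xi$-orthogonal projection onto their span is analytic in $(t,z)$. This gives the expansion, and the derivatives of order $\alpha$ of the remainder are $O(|p|^{1-|\alpha|})$.

Away from $0$ the symbol is smooth, by Lemma 4.1(b). A dyadic decomposition now bounds the kernel of the remainder by $O(|x|^{-d-1})$. The homogeneous term is the Fourier transform of the stated dipole kernel. ∎

**Lemma B.2.** *For fixed $N$ and $\ell\to\infty$, the law of $\ell^{d/2}\bar\eta\in\mathbb R^m$ under $\nu$ converges to the Gaussian law on $\mathcal H$ with density proportional to $e^{-v\cdot Qv/2}$. Expectations converge for continuous functions bounded by $Ce^{t\,v\cdot Qv/2}$ with $t<1$. For large $\ell$ and all real $F$,*
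$$
\int e^{(F,\bar\eta)}\nu(d\bar\eta)\le2e^{(F,\mathcal PF)/2}.
$$

*Proof.* For each $j\le d$, fix a path in $G$ from a vertex $o$ to $o+e_j$. Concatenating $\ell$ of its translates gives an integer cycle $M^j$ on $G_\ell$. Its spatial average is $\ell^{1-d}$ times a fixed vector.

The flux $\sum_e\tau_eM_e$ equals $\ell e_j$ for this cycle, and it vanishes on $\operatorname{Ran}d_1^*$. So the fields $(Nc)^{-1/2}M^j$ have linearly independent projections to $\mathcal H$. The rescaled support of $\nu$ is therefore a finite union of cosets of $\ell^{1-d/2}\mathcal L_*$, for a fixed lattice $\mathcal L_*$ of $\mathcal H$.

Since $d\ge3$, the mesh tends to zero. The Riemann sums converge uniformly over the cosets, which gives the first two claims. For the last one, complete the square and use the same uniformity. ∎
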